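\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
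\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Transchromatic periodicity of root invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Mahowald and Ravenel conjectured that the root invariant turns \(v_n\)-periodic families into \(v_{n+1}\)-periodic ones. We decide the \(E(n+1)\)-local form of this conjecture for type \(n\) complexes at every prime and height. It holds, along arithmetic progressions, exactly when the height \(n\) Morava stabilizer group has no non-central \(p\)-torsion. At these heights we also determine the stems of the ordinary root invariants of every \(K(n)\)-locally non-trivial family, up to a bounded error. Both results hold at all heights for families of Adams--Novikov filtration at most \(n+1\). The exceptional families come from Euler classes in equivariant Morava \(K\)-theories.
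\end{abstract}
\maketitle

\section{Introduction}
The theorems of Lin and Gunawardena identify the \(p\)-complete \((-1)\)-sphere with the inverse limit of the stunted projective or lens spectra \(P_{-N}\). Mahowald's root invariant records where a homotopy class first appears in this tower. Given \(\alpha\in\pi_dX\), take the least \(N\) for which \(\alpha\) is non-zero in \(\pi_{d-1}(P_{-N}\wedge X)\). Its lifts to the bottom cell form a coset
\[
R(\alpha)\subset\pi_{d+N-1}X.
\]
Bruner and Greenlees recast this equivariantly \cite{BG}: one lifts \(\alpha\) through geometric fixed points, divides by the Euler class as often as possible, and forgets the action.

Euler classes are known to move information up the chromatic tower. In motivic and Real bordism, Beaudry--Hill--Shi--Zeng found that a Toda bracket of two copies of \(\bar v_n\) with a power of the Euler class produces \(\bar v_{n+1}\) \cite{BHSZ}. The corresponding prediction for finite spectra is the redshift conjecture of Mahowald and Ravenel \cite{MR87, MR93}: the root invariants of a \(v_n\)-periodic family should be \(v_n\)-torsion and \(v_{n+1}\)-periodic. In particular, stems should be multiplied by \(|v_{n+1}|/|v_n|\).

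The evidence has come mostly from low heights. We have \(\alpha_i\in R(p^i)\) at odd primes and \(\beta_i\in R(\alpha_i)\) for \(p\geq 5\) \cite{MR93, Sadofsky}, and Behrens obtained results at \(p=3\) \cite{Behrens}. At all heights, the Tate construction is known to lower chromatic complexity \cite{MS, HovSad, AMS}, and Shick proved algebraic analogues over finite subalgebras of the Steenrod algebra \cite{Shick}. Behrens and Carlisle explained how the conjecture relates to equivariant self maps \cite{BC}, which Burklund--Hausmann--Levy--Meier have now constructed \cite{BHLM}. Such self maps divide a family by growing powers of the Euler class. The difficulty is to show that no further division is possible.

Throughout, spectra are \(p\)-local and \(n\geq 1\). Call \(n\) \emph{tame} if the height \(n\) Morava stabilizer group has no non-central element of \(p\)-power order. Explicitly, either \(p\) is odd and \((p-1)\nmid n\), or \(p=2\) and \(n\) is odd. Otherwise call \(n\) \emph{wild}. Let \(Y\) be a finite spectrum of type \(n\) with a \(v_n\)-self map \(v\). Call \(\alpha\in\pi_\ast Y\) \emph{admissible} if its image in \(\pi_\ast L_nY=\pi_\ast L_{K(n)}Y\) is non-zero and, when \(n\) is wild, has Adams--Novikov filtration at most \(n+1\).

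\begin{theorem*}
If \(\alpha\) is admissible, then as \(k\to\infty\),
\[
|R(v^k\alpha)|=\frac{p^{n+1}-1}{p^n-1}\,|v^k\alpha|+O(1).
\]
\end{theorem*}

Replacing \(Y\) with \(L_{n+1}Y\) in the definition gives the \(E(n+1)\)-root invariant \(R_{n+1}(\alpha)\subset\pi_\ast L_{n+1}Y\), when it exists (compare \cite{Behrens}). Here we find the periodic family itself.

\begin{theorem*}
If \(\alpha\) is admissible, then every \(v^k\alpha\) has an \(E(n+1)\)-root invariant. Every arithmetic progression of exponents \(k\) contains a subprogression along which these root invariants contain a \(v_{n+1}\)-periodic family of non-zero \(v_n\)-torsion classes.
\end{theorem*}

At wild heights, the filtration hypothesis cannot be dropped.

\begin{theorem*}
For every wild \(n\), there are a finite spectrum \(Y\) of type \(n\) and a class \(\alpha\in\pi_\ast Y\), non-zero in \(\pi_\ast L_nY\), such that no \(v^k\alpha\) has an \(E(n+1)\)-root invariant.
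\end{theorem*}

The first theorem passes to the stable stems. Its filtration range includes the line \(n\) of the Greek letter elements.

\begin{corollary*}
Let \(g\colon Y\to S^0\) be a map, let \(\alpha\in\pi_\ast Y\), and put \(\alpha_k=gv^k\alpha\). Suppose that \(\alpha_{k_0}\) is non-zero in \(\pi_\ast L_{K(n)}S^0\), with filtration at most \(n+1\) if \(n\) is wild. Then along an arithmetic progression starting at \(k_0\),
\[
|R(\alpha_k)|=\frac{p^{n+1}-1}{p^n-1}\,|\alpha_k|+O(1).
\]
\end{corollary*}

Our main external input, besides equivariant periodicity, is a cohomology computation of Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou \cite{BMR}. They used it to prove weak chromatic splitting in coheight one at the tame heights for odd primes. We carry their construction over to the Tate spectrum, with enough continuity to control its filtration. Our arguments at the other heights also bear on chromatic splitting, but the results we put forward are those on root invariants.

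Two limitations should be stated. We say nothing about families that are visible telescopically but vanish in \(L_nY\). Also, the second and third theorems concern \(R_{n+1}\). For the ordinary root invariant we determine the stem up to a bounded error, and not the coset.

\section{Non-trivial classes in \texorpdfstring{\((L_{n+1}S^0)^{tC_p}\)}{the Tate spectrum}}

\subsection{The Tate tower}
From now on \(h=n+1\). Let \(\lambda\) be a faithful complex character of \(C_p\), with Euler class \(a_\lambda\colon S^0\to S^\lambda\). Let \(\tE_0=S^0\), let \(\tE_1\) be the cofiber of \(C_{p+}\to S^0\), and define \(\tE_N\) for all \(N\) by \(\tE_{N+2}=S^\lambda\wedge\tE_N\). There are cofiber sequences \(C_{p+}\wedge S^N\to\tE_N\to\tE_{N+1}\). For a spectrum \(Z\) with \(C_p\)-action, put
\[
F_NZ=(\tE_{-N}\wedge Z)^{hC_p},\qquad Q_NZ=\Sigma(\tE_{-N}\wedge Z)_{hC_p}.
\]
These sit in cofiber sequences
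\begin{equation}\label{eq:tower}
F_NZ\to Z^{tC_p}\to Q_NZ,\qquad \Sigma^{1-N}Z\to Q_NZ\to Q_{N-1}Z.
\end{equation}
If the action is trivial, then \(Q_NZ=\Sigma P_{-N}\wedge Z\).

\begin{notation}
Write \(\Phi W\) for the geometric fixed points of a genuine \(C_p\)-spectrum \(W\). For \(y\in\pi_\ast\Phi W\), let \([y]_N\) be its image under \(\Phi W\to W^{tC_p}\to Q_NW\), or its further image in \(\pi_\ast Q_NL_hW\). For trivial actions, these are the classes that define \(R\) and \(R_{n+1}\).
\end{notation}

If \(W\) is finite and \(X\) has trivial action, then induction on cells gives
\begin{equation}\label{eq:finite}
(X\wedge W)^{tC_p}\simeq X^{tC_p}\wedge\Phi W.
\end{equation}
We also use the theorem of Hovey and Sadofsky that Tate spectra of \(L_n\)-local spectra are \(L_{n-1}\)-local \cite{HovSad}. They therefore vanish after smashing with a type \(n\) complex.

\subsection{The Gross--Torii field}
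Fix a finite field \(\kappa\) containing \(\F_{p^n}\) and \(\F_{p^h}\). For \(r=n,h\), let \(\Gamma_r\) be the Honda formal group over \(\kappa\), let \(\bS_r\) be its automorphism group, and let \(E_r\) be its Lubin--Tate spectrum. Let \(S\bS_h\) be the kernel of the reduced norm \(\bS_h\to\Z_p^\times\), and let \(\bS_h^1\) be the preimage of the roots of unity.

Put \(I_n=(p,u_1,\dots,u_{n-1})\) and
\[
\cK=(\pi_0E_h/I_n)[u_n^{-1}]=\kappa(\!(u_n)\!).
\]
Over \(\cK\), the \(p\)-divisible group \(\bG\) of \(E_h\) has an identity component \(\bG^\circ\) of height \(n\) and an \'etale quotient of height one. Let \(\cL/\cK\) be the Gross--Torii extension, which classifies isomorphisms \(\Gamma_n\cong\bG^\circ\). It is a totally ramified Galois extension with group \(\bS_n\). The group \(\bS_h\times\bS_n\) acts continuously on \(\cL\) and on its completion \(\hL\) \cite[\S1]{BMR}. All group cohomology below is continuous, and \(C(-,-)\) denotes continuous functions.

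\begin{theorem}[{\cite[Theorem D]{BMR}}]\label{thm:BMR}
The group \(H^i(S\bS_h;\hL)\) is isomorphic to \(\kappa\) for \(i=0\) and \(i=h\), and is zero otherwise. An element \(a\in\Z_p^\times\) acts on \(H^h\) as \(a^n\).
\end{theorem}

All profinite sets \(T\) below are metrizable.

\begin{lemma}\label{lem:parameters}
If \(H\subset\bS_h\) is a closed subgroup and each \(H^i(H;\hL)\) is finite, then
\[
H^i\big(H;C(T,\hL)\big)\cong C\big(T,H^i(H;\hL)\big).
\]
\end{lemma}
\begin{proof}
The cochain groups \(C^i\) and the cocycle groups \(Z^i\) are Polish groups with a basis of open subgroups. The differential \(C^{i-1}\to Z^i\) has image of finite index, so it is open by the open mapping theorem. A continuous map from \(T\) lifts along an open surjection of such groups, by successive approximation with locally constant functions. Hence \(C(T,-)\) commutes with the passage to cocycles, coboundaries and cohomology.
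\end{proof}

The same exactness gives the Hochschild--Serre spectral sequences used below.

\begin{corollary}\label{cor:euler}
If \(n\) is tame, then \(H^\ast(\bS_h^1;\hL)\) is finite dimensional over \(\kappa\), with Euler characteristic \(1\).
\end{corollary}
\begin{proof}
For odd \(p\), the roots of unity act non-trivially on \(H^h(S\bS_h;\hL)\), and only \(H^0\) remains.

For \(p=2\), the Hochschild--Serre \(E_2\)-term is \(\kappa[t]\{1,y\}\). Here \(|y|=h\), and \(t\in H^1(\bS_h^1;\F_2)\) is the reduced norm. The only element of order \(2\) in \(\bS_h^1\) is \(-1\), and its norm is \(1\) because \(h\) is even. Quillen's theorem \cite[Proposition 13.4]{Quillen} shows that \(t\) is nilpotent. This forces \(d_{h+1}y\) to be a unit multiple of \(t^{h+1}\). The cohomology is therefore \(\kappa[t]/t^{h+1}\), with \(h\) even.
\end{proof}

\subsection{Detecting classes via perfection}
Let \(P\) be a perfect \(\F_p\)-algebra with a formal group \(\Gamma\) of exact height \(r\). Lurie constructs a \(K(r)\)-local even periodic commutative ring spectrum \(E(P,\Gamma)\) on which the sequence \(I_r\) is regular, with quotient \(P\) \cite[Theorems 5.0.2 and 5.4.1]{Lurie}. If \(B\) is complex periodic and \(K(r)\)-local, the space of ring maps \(E(P,\Gamma)\to B\) is the set of maps from \((P,\Gamma)\) to \(\pi_0B/I_r\) with its formal group.

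Write \(E_r(T)=E(C(T,\kappa),\Gamma_r)\). Let \(S_\kappa\) be the spherical Witt vectors of \(\kappa\), a finite wedge of \(p\)-complete spheres. The cosimplicial ring \(E_r(\bS_r^\bullet)\) is the \(K(r)\)-local Amitsur complex of \(S_\kappa\to E_r\) \cite{DH}. Its \(\Tot\)-tower is pro-constant, and \(K(r)\)-local modules descend along it \cite[Propositions 3.22 and 10.10]{Mathew}.

\begin{proposition}\label{prop:perfection}
For \(B=E_h(T)\) there is a unit-preserving map of spectra
\[
B^{tC_p}\to E\big(C(T,\cK)^{\mathrm{perf}},\bG^\circ\big),
\]
natural for commutative ring maps between rings of this form.
\end{proposition}
\begin{proof}
We use the tower underlying Stapleton's transchromatic characters \cite{Stapleton}. Let \(B_j\) be obtained from \(B^{BC_{p^j}}\) by inverting the Euler classes of the characters of order \(p\), so that \(B_1=B^{tC_p}\). Using the surjections \(C_{p^{j+1}}\to C_{p^j}\), form
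\[
B_\infty=L_{K(n)}\colim_j B_j^{h\Aut(C_{p^j})}.
\]
Averaging over \(\Aut(C_p)\) gives a natural unit-preserving map \(B_1\to B_\infty\). It remains to identify \(B_\infty\).

The sequence \(I_n\) is regular on \(\pi_0B_j\), with quotient \(C(T,\cK_j)\), where
\[
\cK_j=\big(\kappa[[u_n,x]]/[p^j](x)\big)[x_1^{-1}],\qquad x_1=[p^{j-1}](x).
\]
Write \([p](x)=g(x^{p^n})\), with \(g(y)=u_ny+\cdots\). After inverting \(x_1\), the relation becomes \(g(x_1^{p^n})/x_1^{p^n}=0\). Its left side is congruent to \(u_n\) modulo \(x\), so we can solve for \(u_n\), and \(\cK_j=\kappa(\!(x)\!)\).

On the other hand, \(\operatorname{Spec}\cK_j\) is the part of \(\bG[p^j]_{\cK}\) lying over the generators of the \'etale quotient. Its geometric points have multiplicity \(p^{nj}\), and \(\Aut(C_{p^j})\) permutes them simply transitively. The fixed field is thus purely inseparable of degree \(p^{nj}\) over \(\cK\), so it is \(\cK^{1/p^{nj}}\). By the normal basis theorem there is no higher cohomology.

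Consequently \(B_\infty/I_n\) is even periodic, with \(\pi_0=C(T,\cK)^{\mathrm{perf}}\). Since \(B_\infty\) is \(I_n\)-complete, it is even and \(I_n\) is regular on it. The map to \(B_\infty\) supplied by Lurie's universal property is an equivalence modulo \(I_n\), hence an equivalence.
\end{proof}

We record for later use that the case \(j=1\) gives
\begin{equation}\label{eq:valuation}
\operatorname{ord}_x(u_n)=[\cK_1:\cK]=p^{n+1}-p^n.
\end{equation}

\begin{definition}
Let \(H=\bS_h^1\) if \(n\) is tame, and \(H=S\bS_h\) if \(n\) is wild. The action of \(H\times\bS_n\) on \((\hL,\Gamma_n)\) gives a bicosimplicial ring. Put
\[
A^t(T)=\Tot\, E\big(C(T\times H^\bullet\times\bS_n^t,\hL),\Gamma_n\big),\qquad A(T)=\Tot A^\bullet(T).
\]
We omit \(T\) when it is a point.
\end{definition}

These rings are modeled on the ring \(\mathbb A_h\) of \cite{BMR}. Let \(C(T,S^0)\) be the colimit of the spectra \(F(T_{i+},S^0)\) over the finite quotients \(T_i\) of \(T\). The field \(\hL\) is perfect \cite[\S1]{BMR}, so Proposition~\ref{prop:perfection}, applied to \(E_h(T\times\bS_h^\bullet)\), gives maps
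\begin{equation}\label{eq:theta}
\theta_T\colon\big(C(T,S^0)\wedge L_hS^0\big)^{tC_p}\to A(T).
\end{equation}
They are natural in \(T\) and preserve units.

\begin{proposition}\label{prop:A}
The natural map \(L_{K(n)}(C(T,S^0)\wedge A)\to A(T)\) is an equivalence. If \(Y\) is finite of type \(n\) and \(\alpha\in\pi_\ast Y\) is admissible, then \(\alpha\) is non-zero in \(\pi_\ast(A\wedge Y)\).
\end{proposition}
\begin{proof}
Use any vertex of \([t]\) to regard \(A^t(T)\) as an \(E_n\)-module. By Lemma~\ref{lem:parameters}, the spectral sequence for \(A^t(T)/I_n\) has \(E_2\)-term
\[
C\big(T\times\bS_n^t,H^\ast(H;\hL)\big)[u^{\pm1}],
\]
which has finitely many rows. It follows that \(A^0\) is a finite \(E_n\)-module, and that \(A^t(T)\) is its \(K(n)\)-local base change to \(E_n(T\times\bS_n^t)\). By descent, \(A\) is a dualizable \(K(n)\)-local \(S_\kappa\)-algebra, and the base change of \(A(T)\) to \(E_n\) is \(A^0(T)\). The first claim follows, since it holds after this base change.

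Suppose \(n\) is tame. We argue as for the Becker--Gottlieb transfer. The unit of a dualizable algebra followed by its trace is multiplication by its categorical dimension. After base change to \(E_n\), the dimension of \(A\) is the Euler characteristic of \(A^0/I_n\), which is \(1\) by Corollary~\ref{cor:euler}. So \(L_{K(n)}S_\kappa\), and hence \(L_{K(n)}S^0\), is a retract of \(A\).

Suppose \(n\) is wild. Let \(D^\bullet\) be the diagonal of the bicosimplicial ring defining \(A\), and consider the cofiber sequence
\[
E_n(\bS_n^\bullet)\wedge Y\to D^\bullet\wedge Y\to C^\bullet.
\]
The first term computes the Adams--Novikov spectral sequence of \(S_\kappa\wedge L_nY\). A Landweber filtration of \(BP_\ast Y\) filters the first map on homotopy groups by the inclusions
\[
C(\bS_n^\bullet,\kappa u^i)\subset C\big((H\times\bS_n)^\bullet,\hL u^i\big).
\]
By Theorem~\ref{thm:BMR}, Lemma~\ref{lem:parameters} and the Eilenberg--Zilber theorem, their cokernels have no cohomology below degree \(h\). Thus every class in \(\pi_\ast\Tot C^\bullet\) has filtration at least \(h\). The connecting map raises filtration by one, because the first map is injective on homotopy in each cosimplicial degree. So the kernel of \(\pi_\ast L_nY\to\pi_\ast(A\wedge Y)\) lies in filtration at least \(h+1=n+2\).
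\end{proof}

\subsection{Convergence}
A non-zero class in the Tate spectrum of a non-connective spectrum could vanish in every \(Q_N\). The parameter \(T\) lets us exclude this.

\begin{theorem}\label{thm:detection}
Let \(W\) be a finite \(C_p\)-spectrum with \(\Phi W\) of type \(n\), and let \(y\in\pi_d\Phi W\) be admissible. Then \([y]_N\) is non-zero in \(\pi_dQ_NL_hW\) for large \(N\).
\end{theorem}
\begin{proof}
Put \(Z=L_hW\). If the conclusion fails, then by \eqref{eq:tower} the image of \(y\) in \(\pi_dZ^{tC_p}\) lifts to some \(y_i\in\pi_dF_iZ\) for every \(i\geq0\).

The tower \(F_\ast\) of any spectrum with \(C_p\)-action has trivial limit, since \(a_\lambda\) is non-equivariantly null. The functor \(F_0/F_N\) commutes with wedges, since \(\tE_0/\tE_{-N}\) is a finite free complex. Hence the maps
\[
\bigvee_{i<N}F_iZ/F_NZ\to\bigvee_{i\geq 0}F_0Z/F_NZ
\]
give in the limit a map \(\prod_iF_iZ\to F_0(\bigvee_iZ)\).

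Let \(T=\mathbb N\cup\{\infty\}\), so that \(\bigvee_iS^0\) is the fiber of evaluation at \(\infty\) on \(C(T,S^0)\). The sequence \((y_i)\) now defines a class in \(\pi_d(C(T,S^0)\wedge Z)^{tC_p}\) whose value is \(y\) at each \(i\in\mathbb N\) and \(0\) at \(\infty\). Apply \eqref{eq:finite} and \(\theta_T\). By Proposition~\ref{prop:A}, we land in
\[
\pi_d\big(A(T)\wedge\Phi W\big)=C\big(T,\pi_d(A\wedge\Phi W)\big),
\]
the group of locally constant functions. So \(y\) is zero in \(\pi_d(A\wedge\Phi W)\), contradicting Proposition~\ref{prop:A}.
\end{proof}

\section{Application to root invariants}

\subsection{Equivariant self maps}
A finite \(C_p\)-spectrum \(W\) has \emph{type \((n+1,n)\)} if its underlying spectrum has type \(n+1\) and \(\Phi W\) has type \(n\). Balmer and Sanders showed that such spectra exist, and that the underlying type is at most \(n+1\) whenever \(\Phi W\) has type \(n\) \cite{BS}. We need one case of the equivariant periodicity theorem.

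\begin{theorem}[\cite{BHLM}]\label{thm:BHLM}
If \(W\) has type \((n+1,n)\), then for some \(V\in RO(C_p)\) there is a map \(w\colon\Sigma^VW\to W\) whose underlying map is a \(v_{n+1}\)-self map and for which \(\Phi w\) is a \(v_n\)-self map.
\end{theorem}

Since we work \(p\)-locally, after squaring \(w\) we may take \(V=d+M\lambda\). Then \(w\) induces maps \(\Sigma^dQ_NW\to Q_{N+2M}W\), compatible with \eqref{eq:tower}, and
\begin{equation}\label{eq:shift}
w[y]_N=[(\Phi w)y]_{N+2M}.
\end{equation}
These maps become equivalences when \(W\) is replaced by \(L_hW\). Put
\[
\nu=\frac{p^{n+1}-p^n}{p^n-1}.
\]

\begin{lemma}\label{lem:degree}
We have \(2M=\nu d\).
\end{lemma}
\begin{proof}
After passing to a power, \(\Phi w\) acts on \(BP_\ast\Phi W\) as \(v_n^e\), where \(d=2e(p^n-1)\) \cite[\S4]{HovStr}. The module \(\pi_\ast(E_h\wedge W)^{hC_p}\) is finitely generated over \(E_h^\ast BC_p\), and through the Thom isomorphism \(w\) acts on it as an automorphism. Inverting the Euler class \(x\) gives
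\[
\pi_\ast E_h^{tC_p}\otimes_{BP_\ast}BP_\ast\Phi W,
\]
which is non-zero and killed by a power of \(I_n\). Its reduction modulo \(I_n\) is therefore a non-zero vector space over \(\cK_1\). On it, \(w\) acts as a unit times \(x^{-M}u_n^e\) and maps a \(\kappa[[x]]\)-lattice onto itself. By \eqref{eq:valuation}, \(M=e(p^{n+1}-p^n)\).
\end{proof}

Fix \(Y\) and \(v\) as in the introduction, and give \(Y\) the trivial action. Let \(M_hY\) be the fiber of \(L_hY\to L_nY\).

\begin{lemma}\label{lem:approximation}
There is a filtered system of finite \(C_p\)-spectra \(W\) of type \((n+1,n)\), with compatible maps \(q\colon W\to Y\) and sections \(s\) of \(\Phi q\), such that \(\colim L_hW\simeq M_hY\) as spectra with \(C_p\)-action over \(L_hY\). There is also a map \(i\colon Y\to W'\), with \(W'\) of type \((n+1,n)\), for which \(\Phi i\) is split injective.
\end{lemma}
\begin{proof}
Consider the thick ideal of finite \(C_p\)-spectra whose underlying type is at least \(n+1\) and whose geometric fixed points have type at least \(n\). Let \(\cC\to S^0\) be the cellular approximation by this ideal. Its cofiber is annihilated by a spectrum of type \((n+1,n)\). The thick subcategory theorem then gives \(\Phi(\cC\wedge Y)\simeq Y\). On underlying spectra, \(\cC\) is \(L_n\)-acyclic and \(\cC\to S^0\) is a \(K(h)\)-equivalence, so \(L_h(\cC\wedge Y)\simeq M_hY\).

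Write \(\cC\wedge Y\) as a filtered colimit of members of the ideal. The identity of \(Y\) factors through the geometric fixed points of one of them, and we keep the part of the system beyond that one. For the last claim, apply the first to the dual of \(Y\) and dualize.
\end{proof}

Maps of type \(n\) complexes commute with suitable powers of \(v_n\)-self maps \cite{HS}. We may therefore choose self maps \(w\) of \(W\) and \(w'\) of \(W'\) as in Theorem~\ref{thm:BHLM}, with
\begin{equation}\label{eq:commute}
(\Phi w)\circ s=s\circ v^j,\qquad (\Phi w')\circ\Phi i=\Phi i\circ v^j
\end{equation}
for some \(j>0\), and we may replace \(j\) by any multiple. By Lemma~\ref{lem:degree}, both shift \(N\) by \(\nu j|v|\).

\subsection{The stems of root invariants}

\begin{theorem}\label{thm:stems}
If \(\alpha\in\pi_\ast Y\) is admissible, then each \(R_{n+1}(v^k\alpha)\) exists. Both \(|R(v^k\alpha)|\) and \(|R_{n+1}(v^k\alpha)|\) differ from
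\[
\frac{p^{n+1}-1}{p^n-1}\,|v^k\alpha|
\]
by a bounded amount.
\end{theorem}
\begin{proof}
The classes \(v^k\alpha\) are all admissible, because \(v\) is an equivalence on \(L_nY\). Treating each residue modulo \(j\) separately, we may assume \(k=jl\).

For some \(N_0\ll0\) we have \([s\alpha]_{N_0}=0\) in \(\pi_\ast Q_{N_0}W\), by connectivity. Applying \(w^l\) and then \(q\), and using \eqref{eq:shift} and \eqref{eq:commute}, we get
\[
[v^k\alpha]_{N_0+\nu k|v|}=0\quad\text{in the tower for }Y.
\]

The class \(\Phi i(\alpha)\) is admissible, since \(\Phi i\) is split injective. By Theorem~\ref{thm:detection}, it is non-zero in \(\pi_\ast Q_{N_1}L_hW'\) for some \(N_1\). It stays non-zero under the equivalence \((w')^l\), and the result is the image under \(i\) of \([v^k\alpha]_{N_1+\nu k|v|}\). Hence
\[
[v^k\alpha]_{N_1+\nu k|v|}\neq0\quad\text{in the tower for }L_hY.
\]

In both towers, then, \(v^k\alpha\) first appears at \(N=\nu k|v|+O(1)\). The root invariant lies in stem \(|v^k\alpha|+N-1\), and \(1+\nu=(p^{n+1}-1)/(p^n-1)\).
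\end{proof}

\begin{corollary}\label{cor:sphere}
Let \(\alpha_k=gv^k\alpha\) for a map \(g\colon Y\to S^0\). Suppose that \(\alpha_{k_0}\) is non-zero in \(\pi_\ast L_{K(n)}S^0\). If \(n\) is wild, suppose also that it has filtration at most \(n+1\) in the \(K(n)\)-local Adams--Novikov spectral sequence. Then for some \(j>0\), the classes \(\alpha_k\) with \(k\in k_0+j\mathbb N\) are non-zero and satisfy
\[
|R(\alpha_k)|=\frac{p^{n+1}-1}{p^n-1}\,|\alpha_k|+O(1).
\]
\end{corollary}
\begin{proof}
Write \(L_{K(n)}S^0\) as the limit of the spectra \(L_nY'\), for a tower of type \(n\) generalized Moore spectra \(Y'\). Their homotopy groups and \(E_2\)-terms are finite in each degree. Hence the homotopy of \(L_{K(n)}S^0\), and each page of its spectral sequence, is the corresponding limit. So the image \(\alpha'\) of \(\alpha_{k_0}\) in some \(\pi_\ast Y'\) is admissible.

For suitable \(j\), the image of \(\alpha_{k_0+jl}\) is \((v')^l\alpha'\), with \(v'\) a \(v_n\)-self map of \(Y'\). Applying a map of spectra can only delay the first appearance of a class in the tower. Theorem~\ref{thm:stems} for \(Y'\) thus gives the upper bound. The class \(v^{k_0}\alpha\) is admissible as well, and the same theorem for \(Y\) gives the lower bound.
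\end{proof}

\begin{remark}
For \(p=2\) and \(n\geq2\), the ratio is at most \(7/3\). All but finitely many members of these families therefore satisfy the Bredon--L\"offler inequality \(|R(\alpha)|\leq3|\alpha|\) discussed in \cite{BG}.
\end{remark}

\subsection{Periodic families of root invariants}
We first show that in large degrees the monochromatic layer sees the whole tower.

\begin{lemma}\label{lem:injective}
There is a constant \(D\) such that \(\pi_dQ_NM_hY\to\pi_dQ_NL_hY\) is injective whenever \(d+N\geq D\).
\end{lemma}
\begin{proof}
It suffices to lift each \(z\in\pi_{d+1}Q_NL_nY\) to \(Q_NL_hY\). The endomorphism ring of \(L_nY\) has trivial Tate spectrum, so some power \(a_\lambda^c\) is equivariantly null on \(L_nY\). Thus \(Q_NL_nY\to Q_{N-2c}L_nY\) is null for every \(N\), and \(z\) comes from
\[
\pi_{d+N}(Z\wedge L_nY),\qquad Z=\Sigma^NP_{-N}^{-N+2c-1}.
\]
By James periodicity, only finitely many spectra \(Z\) occur.

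For each of them, \(\pi_\ast(Z\wedge L_nY)=v^{-1}\pi_\ast(Z\wedge L_hY)\). This module is finite in each degree \cite[\S8]{HovStr}, so it is finitely generated over \(\Z[v^{\pm1}]\). Hence \(\pi_\ast(Z\wedge L_hY)\) maps onto it in all large degrees.
\end{proof}

\begin{theorem}\label{thm:periodic}
Let \(\alpha\in\pi_\ast Y\) be admissible, and fix an arithmetic progression in \(\mathbb N\). There are a subprogression \(k_0+j\mathbb N\), a finite spectrum \(W\) of type \(n+1\) with a \(v_{n+1}\)-self map \(w\), a map \(q\colon W\to Y\) and a class \(\beta\in\pi_\ast L_{n+1}W\), such that
\[
qw^l\beta\in R_{n+1}(v^{k_0+jl}\alpha)\qquad\text{for all }l\geq0.
\]
These classes are non-zero and are killed by a fixed power of \(v\).
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:approximation}, the classes \([sv^k\alpha]_N\) define elements of \(\pi_\ast Q_NM_hY\). Let \(N(k)\) be the least \(N\) for which this element is non-zero. The two bounds in the proof of Theorem~\ref{thm:stems} apply to it, so \(c(k)=N(k)-\nu k|v|\) takes finitely many values. Choose \(k_0\) in the given progression with \(c(k_0)\) maximal, and put \(N=N(k_0)\).

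The functor \(Q_{N-1}\) commutes with colimits. So we may choose \(W\) in the system of Lemma~\ref{lem:approximation} for which \([sv^{k_0}\alpha]_{N-1}\) is already zero in \(\pi_\ast Q_{N-1}L_hW\). Then \([sv^{k_0}\alpha]_N\) is the image of a class \(\beta\in\pi_\ast L_hW\) on the bottom cell. Choose \(w\) and \(j\) as in \eqref{eq:commute}, with \(j\) a multiple of the modulus of the progression.

By \eqref{eq:shift}, the class \([sv^{k_0+jl}\alpha]_{N+\nu jl|v|}\) is the image of \(w^l\beta\) on the bottom cell. In particular it vanishes one stage earlier, so \(c(k_0+jl)\geq c(k_0)\). Maximality gives equality, which says that this class is non-zero in the tower for \(M_hY\). For large \(l\), Lemma~\ref{lem:injective} shows that it is non-zero in the tower for \(L_hY\). Thus \(qw^l\beta\in R_{n+1}(v^{k_0+jl}\alpha)\), and we discard the finitely many remaining \(l\).

Finally, \(v^rq=0\) for some \(r\), because the underlying spectrum of \(W\) has type \(n+1\).
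\end{proof}

\section{Exceptional families from Morava \texorpdfstring{\(K\)}{K}-theories}
Now let \(n\) be wild. For odd \(p\), let \(G=C_p\) and \(e=p-1\). For \(p=2\), let \(G=C_4\) and \(e=2\). Write \(n=em\). The field \(F=\Q_p(\zeta_{|G|},\zeta_{p^m-1})\) has degree \(n\), so \(\mathcal O_F\) embeds in the endomorphisms of \(\Gamma_n\). This gives a subgroup \(G\times\Theta\subset\bS_n\), with \(\Theta\) cyclic of order \(p^m-1\). Let \(\gamma\) generate \(G\), and define a real representation of \(G\) by
\[
U=\begin{cases}\tfrac{n+4}{2}\,\lambda& p\text{ odd},\\ (n+2)\sigma& p=2,\end{cases}
\]
where \(\sigma\) is the sign representation. We will show that the Euler class \(a_U\) is non-zero in \(E_n\) and dies after smashing with the \(K(n+1)\)-local sphere.

\subsection{A non-zero Euler class}
We detect \(a_U\) in a sparse equivariant quotient of \(E_n\). At \(p=2\), this is a Lubin--Tate form of the integral Morava \(K\)-theories of Beaudry--Hill--Lawson--Shi--Zeng \cite{BHLSZ}, and the generators below are analogues of those in \cite{BHSZModels}. The vanishing range comes from the gap argument of Hill--Hopkins--Ravenel \cite{HHR}.

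\begin{lemma}\label{lem:generators}
There are \(\Theta\)-invariant classes \(t_a\in\pi_{2(p^a-1)}E_n\), for \(1\leq a<m\), such that the \(\gamma^it_a\) with \(0\leq i<e\) form a regular sequence generating a \(G\)-stable ideal \(J\). The quotient \(\pi_0E_n/J\) is a power series ring over \(W(\kappa)\), and \((\pi_\ast E_n/J)^\Theta\) is \(\pi_0E_n/J\) with an invertible class of degree \(2(p^m-1)\) adjoined.
\end{lemma}
\begin{proof}
Choose a unit \(u\in\pi_2E_n\) on which \(\Theta\) acts by a character \(\chi\), necessarily faithful. Let \(\fm\subset\pi_0E_n\) be the maximal ideal. Since \(v_a\) is invariant modulo \(I_a\), the weights of \(\Theta\) on \(\fm/(p,\fm^2)\) are the \(\chi^{1-p^a}\) for \(1\leq a<n\). The non-trivial weights are those with \(1\leq a<m\), each with multiplicity \(e\).

Deformation theory identifies \(\fm/(p,\fm^2)\), up to a character, with a submodule of \(\mathbb D/p\), where \(\mathbb D\) is the covariant Dieudonn\'e module of \(\Gamma_n\) \cite{Messing}. This module is free of rank one over \(\mathcal O_F\otimes W(\kappa)\). Each weight space of \(\mathbb D/p\) is therefore the uniserial module \(\kappa[\gamma]/(\gamma-1)^e\). So each weight space of \(\fm/(p,\fm^2)\) is a cyclic \(\kappa[G]\)-module.

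Lift a generator of weight \(\chi^{1-p^a}\) to an eigenvector \(y_a\), and put \(t_a=u^{p^a-1}y_a\). The \(\gamma^iy_a\), together with some \(\Theta\)-invariant elements, are power series generators of \(\pi_0E_n\). Hence \(\Theta\) acts trivially on \(\pi_0E_n/J\). It follows that \(J\) is generated by all eigenvectors of non-trivial weight in \(\pi_0E_n\), so it is \(G\)-stable.
\end{proof}

\begin{proposition}\label{prop:nonzero}
The class \(a_U\) is non-zero in \(\pi_0(S^U\wedge E_n)^{hG}\).
\end{proposition}
\begin{proof}
First suppose \((p,n)=(3,2)\), so that \(U=3\lambda\). If \(a_U=0\), then \(E_2\) is an equivariant retract of \(F(S(U)_+,E_2)\). Every class of filtration at least \(6\) in \(\pi_\ast E_2^{hC_3}\) is then zero. This contradicts \(\beta_1^3\neq0\) \cite[\S3]{GHMR}. We exclude this case from now on.

Let \(G_0\) be the kernel of \(U\): it is trivial for odd \(p\) and \(\{\pm1\}\) for \(p=2\). In the latter case \(E_n\) is strongly even as a cofree \(G_0\)-spectrum \cite{HahnShi}. So \(t_a\) lifts uniquely, and hence \(\Theta\)-invariantly, to degree \((2^a-1)\rho\), where \(\rho\) is the regular representation of \(G_0\). In both cases \(E_n/(t_1,\dots,t_{m-1})\) is a Borel \(G_0\times\Theta\)-equivariant \(E_n\)-module. Take its norm in Borel \(E_n\)-modules and put
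\[
K_G=\Big(N_{G_0\times\Theta}^{G\times\Theta}E_n/(t_1,\dots,t_{m-1})\Big)^{h\Theta}.
\]
There is a unit-preserving \(G\)-map \(E_n\to K_G\). We claim that the underlying \(\pi_0K_G\) is \(\pi_0E_n/J\), and that
\begin{equation}\label{eq:gap}
\pi_{-i}K_G^{hG_0}=0\qquad\text{for }0<i<\dim U.
\end{equation}

Let \(p\) be odd. The norm is \(E_n/J\) with the further classes \(\gamma^{p-1}t_a\) coned off. So \(K_G\) is filtered by suspensions of \((E_n/J)^{h\Theta}\) by sums of distinct numbers \(2p^a-1\). By Lemma~\ref{lem:generators}, \(\pi_0\) is as claimed, and \(\pi_{-i}\) vanishes for
\[
0<i<2(p^m-1)-\sum_{a=1}^{m-1}(2p^a-1).
\]
If \(m=1\), the right side is \(2n\), which is at least \(n+4\) since \(p\geq5\). If \(m\geq2\), it is at least \(p^m\geq n+4\).

Let \(p=2\). The odd \(G_0\)-slices of \(E_n\) vanish, and its even slices are \(\Sigma^{l\rho}H\underline{\pi_{2l}E_n}\) \cite[\S2]{HillMeier}. This description persists on coning off a regular sequence and on passing to a summand. The slices of \(K_G\) are thus \(\Sigma^{l\rho}H\underline B\), where \(B=\pi_0E_n/J\) is torsion-free and \(l\) is a multiple of \(2^m-1\). Those with \(l\geq0\) are connective. For \(l>0\),
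\[
\pi_{-i}^{G_0}\Sigma^{-l\rho}H\underline B=\widetilde H^{i-l-1}(\mathbb{RP}^{l-1};B),
\]
which vanishes for \(i\leq l+2\). This proves the vanishing for \(0<i\leq2^m+1\), and \(2^m+1\geq n+1\).

Now suppose \(a_U=0\). Then \(1\in\pi_0K_G^{hG}\) lifts to \((S(U)_+\wedge K_G)^{hG}\). The sphere \(S(U)\) has cells \(G/G_0\times D^i\) with \(i<\dim U\), so by \eqref{eq:gap} the lift comes from the \(0\)-skeleton. That is, \(1\) is a transfer from \(G_0\). Restricting to the underlying spectrum and reducing modulo \(\fm\) gives \(1=0\) in \(\kappa\), a contradiction.
\end{proof}

\subsection{Killing the Euler class}
Put \(\cG=\bS_h\times G\). Let \(\bS'=\bS_h\) for odd \(p\). For \(p=2\), let \(\bS'\) consist of the elements with norm in \(1+4\Z_2\). Because \(n\) is wild, \(\bS'\) has no \(p\)-torsion. Put \(\cG'=\bS'\times G\).

For \(p=2\), the height \(h\) is odd, so \(\cG=\langle(-1,-1)\rangle\times\cG'\). The element \((-1,-1)\) acts trivially on \(\cL\) and on \(U\). At every prime, then, the actions of \(\cG\) on \(\cL\) and \(U\) factor through a projection \(\cG\to\cG'\).

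Let \(X_\bullet\to X'_\bullet\) be the induced map of nerves of action groupoids, where
\[
X_s=\operatorname{Spec}\big(\cL\otimes_{\cK}C(\cG^s,\cK)\big)
\]
and \(X'_s\) is defined likewise.

\begin{lemma}\label{lem:dimension}
The \'etale cohomology \(H^i(X'_\bullet;\F_p)\) vanishes for \(i>n+3\). Its colimit over the finite extensions of \(\kappa\) vanishes for \(i>n+2\).
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:BMR}, \(H^\ast(\bS';\hL)\) is finite and lies in degrees at most \(n+2\). Since \(G\) is cyclic, the groups \(H^i(\cG';\hL)\) are finite, and are \(2\)-periodic for \(i>n+2\). As \(G\) acts faithfully on the field \(\hL\), they also equal \(H^i(\bS';\hL^G)\). These vanish for large \(i\), since \(\bS'\) has finite cohomological dimension and the coefficients are a union of sequential limits of discrete \(p\)-torsion modules. Hence \(H^i(\cG';\hL)=0\) for \(i>n+2\).

Let \(\phi\) be the Frobenius. By Artin--Schreier theory, the \'etale cohomology is computed by the fiber of \(\phi-1\) on the cosimplicial ring of functions on \(X'_\bullet\). We may replace that ring by its completion \(C((\cG')^\bullet,\hL)\). Indeed, in both rings \(\phi-1\) is bijective on the functions of supremum norm less than one, and the quotients by these subgroups agree.

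This gives the first claim, and identifies \(H^{n+3}\) with the cokernel of \(\phi-1\) on \(H^{n+2}(\cG';\hL)\). Enlarging \(\kappa\) extends scalars in this finite dimensional vector space, and \(\phi-1\) becomes surjective over \(\bar\kappa\).
\end{proof}

\begin{proposition}\label{prop:zero}
Let \(Y_0\) be a generalized Moore spectrum of type \(n\). After a finite extension of \(\kappa\), the class \(a_U\) is zero in
\[
\pi_0\big(S^U\wedge Y_0\wedge E_n\wedge L_{K(h)}S^0\big)^{hG}.
\]
\end{proposition}
\begin{proof}
The spectrum \(Z=S^U\wedge Y_0\) defines local systems on \(X'_\bullet\) and \(X_\bullet\). Let \(R\Gamma(X'_\bullet;Z)\) be the limit of the \'etale cohomology spectra of the truncations \(\tau_{\leq i}Z\), and similarly for \(X_\bullet\).

We first show that \(a_U\) is zero in \(\pi_0R\Gamma(X'_\bullet;Z)\). It is zero in \(\pi_0(\tau_{\leq n+2}S^U)^{hG}\). For odd \(p\), this holds by connectivity. For \(p=2\), the class is the integral Euler class of \(U\), which is \((2x)^{m+1}=0\) in \(H^\ast(C_4;\Z)=\Z[x]/4x\). The remaining obstructions lie in \(H^i(X'_\bullet;\pi_iZ)\) for \(i\geq n+3\). These coefficients are iterated extensions of \(\F_p\). By Lemma~\ref{lem:dimension}, the obstruction with \(i=n+3\) dies after a finite extension of \(\kappa\), and all cohomology in higher degrees vanishes.

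So \(a_U\) is also zero in \(\pi_0R\Gamma(X_\bullet;Z)\). Now consider the cosimplicial ring
\[
\mathcal B^\bullet=L_{K(n)}\big(F(G^\bullet_+,E_n)\wedge_{S_\kappa}E_h(\bS_h^\bullet)\big).
\]
It is even periodic with \(I_n\) regular. By Torii's description, recalled in \cite[\S1]{BMR}, \(\pi_0\mathcal B^\bullet/I_n\) is the ring of functions on \(X_\bullet\). \'Etale algebras over this ring lift uniquely to \(K(n)\)-local \(\mathcal B^\bullet\)-algebras. This defines a presheaf of rings \(\mathcal O\) on the affine \'etale site of \(X_\bullet\).

The homotopy presheaves of \(\mathcal O\wedge Z\) are finite extensions of quasi-coherent sheaves, so they have no higher cohomology on affines. Hence the truncations of \(\mathcal O\wedge Z\) are sheaves, and it is their limit. The unit therefore induces a map
\[
R\Gamma(X_\bullet;Z)\to\Tot(\mathcal B^\bullet\wedge Z)\simeq\big(Z\wedge E_n\wedge L_{K(h)}S^0\big)^{hG}
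\]
which takes \(a_U\) to \(a_U\). The equivalence holds because the \(\Tot\)-tower of \(E_h(\bS_h^\bullet)\) is pro-constant.
\end{proof}

\begin{theorem}\label{thm:exception}
For every wild \(n\), there are a finite spectrum \(Y\) of type \(n\) and a class \(\alpha\in\pi_0Y\), non-zero in \(\pi_0L_nY\), such that
\[
[v^k\alpha]_N=0\quad\text{in }\pi_\ast Q_NL_{n+1}Y
\]
for all \(k\geq 0\), all \(N\) and every \(v_n\)-self map \(v\).
\end{theorem}
\begin{proof}
The spectrum \((S^U\wedge E_n)^{hG}\) is a limit, over generalized Moore spectra and skeleta of \(EG\), of spectra with finite homotopy groups. By Proposition~\ref{prop:nonzero}, we can choose \(Y_0\) so that \(a_U\) is non-zero in the homotopy of
\[
Z=(S^U\wedge Y_0\wedge E_n)^{hG}.
\]
This remains true when \(\kappa\) is enlarged as in Proposition~\ref{prop:zero}. By Tate vanishing, the homotopy fixed points here and in that proposition agree with homotopy orbits. So \(a_U\) is zero in \(\pi_0(Z\wedge L_{K(h)}S^0)\).

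The spectrum \(Z\) is a smash product with \(Y_0\), so it is a filtered colimit of finite spectra \(Y\) of type at least \(n\). Far enough along, \(a_U\) lifts to a class \(\alpha\in\pi_0Y\) which is zero in the homotopy of \(Y\wedge L_{K(h)}S^0=L_{K(h)}Y\). Since \(Z\) is \(L_n\)-local, \(\alpha\) is non-zero in \(\pi_0L_nY\), and \(Y\) has type exactly \(n\).

The fiber of \(L_hS^0\to L_{K(h)}S^0\) is \(L_n\)-local. Therefore
\[
(L_hY)^{tC_p}\simeq(L_{K(h)}Y)^{tC_p},
\]
and every \(v^k\alpha\) maps to zero in this spectrum. The claim follows from \eqref{eq:tower}.
\end{proof}

\begin{remark}
The classes \(v^k\alpha\) of Theorem~\ref{thm:exception} do have ordinary root invariants, by the theorems of Lin and Gunawardena. Placed on the bottom cell of \(P_{-N}\wedge Y\), each of these root invariants has chromatic filtration greater than \(n+1\).
\end{remark}

\end{document}
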